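\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\title{Continuum Branched Polymers and\\ the Counting Exponent of Lattice Animals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $a_n$ count the polyominoes, lattice trees or bond animals with $n$ sites on the square lattice, and let $\lambda$ be their growth constant. We prove that $\sum_{n\le N}a_n\lambda^{-n}\le N^{o(1)}$, so that the exponent in the expected law $a_n\approx n^{-\theta}\lambda^n$ is at least the value $1$ predicted by Parisi and Sourlas. For trees and bond animals on $\Z^d$ we obtain $\theta\ge2-2/d$, twice the bound of Madras. The proof is a monotone deformation of the lattice problem into the exactly solvable continuum model of Brydges and Imbrie.
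\end{abstract}

\section{Introduction}

Lattice animals are the standard model of a branched polymer in a good solvent. A \emph{bond animal} is a finite connected subgraph of $\Z^d$, a \emph{lattice tree} is a bond animal without cycles, and a \emph{polyomino} is a finite connected induced subgraph of $\Z^2$. For any one of these classes, let $a_n$ be the number of animals with $n$ vertices, up to translation. Concatenation gives $a_na_m\le a_{n+m}$. Hence $\lambda=\lim a_n^{1/n}$ exists, and $a_n\le\lambda^n$ \cite{klarner,klein}.

The correction to this exponential growth is expected to be a power,
\begin{equation}\label{eq:theta}
a_n=n^{-\theta+o(1)}\lambda^n ,
\end{equation}
with $\theta$ depending only on $d$. In 1981 Parisi and Sourlas \cite{ps} related it to the Yang--Lee edge singularity in $d-2$ dimensions, and predicted $\theta=1$ for $d=2$ and $\theta=3/2$ for $d=3$. Exact enumerations support the planar value \cite{jensen}.

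Two kinds of rigorous result are available. On the lattice, the lace expansion gives $\theta=5/2$ for trees in high dimensions \cite{hs}. In low dimensions the best upper bound known to us is that of Madras \cite{madras}, from 1995:
\[
a_n\le Cn^{-(1-1/d)}\lambda^n .
\]
In the plane this gives $\theta\ge1/2$. In the other direction, polyominoes are known to satisfy $a_n\ge c\,n^{-C\log n}\lambda^n$ \cite{bui}.

In the continuum, Brydges and Imbrie \cite{bi} proved dimensional reduction for polymers of touching spheres, and for soft versions of them. This gives the predicted exponents for spheres when $d=2,3$. Kenyon and Winkler \cite{kw} found an elementary proof, later generalised by Helmuth \cite{helmuth}. These solutions rest on an exact relation between the bond weight and the gradient of a rotationally symmetric repulsion. Lattice animals do not satisfy this relation.

Here we show that one inequality does pass from the continuum to the lattice. \emph{For polyominoes with $d=2$, and for lattice trees and bond animals with any $d\ge2$, there is a constant $C$ such that, for all $N\ge2$,}
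\begin{equation}\label{eq:main}
\sum_{n\le N}n^{1-2/d}\,a_n\lambda^{-n}\ \le\ \exp\!\big(C(\log N)^{d/(d+1)}\big).
\end{equation}
The right-hand side is $N^{o(1)}$, which has three immediate consequences.
\begin{enumerate}[(i)]
\item If \eqref{eq:theta} holds, then $\theta\ge2-2/d$. In the plane, $\theta\ge1$.
\item For $0<\epsilon<1$, the bound $a_n\le n^{-(2-2/d)+\epsilon}\lambda^n$ holds for all but at most $N^{1-\epsilon+o(1)}$ values of $n\le N$.
\item For $d\ge3$, the generating function $\sum_n a_nz^n$ is finite at its critical point $z=1/\lambda$.
\end{enumerate}
For $d=2$ this establishes one half of the Parisi--Sourlas prediction. We prove neither the existence of $\theta$ nor the inequality $\theta\le1$. Like Hammond's bound for self-avoiding polygons \cite{hammond}, statement (ii) concerns most values of $n$, and not every value.

Let us describe the mechanism. The aim is to show that two rooted polymers can be joined at little cost, which in the plane amounts to an inequality $\chi'\ge\kappa\chi^2$ for the rooted generating function. We study polymers whose monomers are rigid bodies of arbitrary shape. As in \cite{kw}, we inflate the interaction and follow the weight that passes through configurations with one cycle. For discs the contributions of a cycle cancel. For general bodies they add up to a square, multiplied by the weight of a polymer with fewer bodies. The joining inequality can therefore be carried backwards along the inflation, by induction on the number of bodies.

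Section~\ref{sec:bodies} proves this comparison and solves the continuum model. Section~\ref{sec:shell} transfers the inequality to a lattice model with long bonds. Section~\ref{sec:animals} represents ordinary animals exactly as polymers of that model, and Section~\ref{sec:count} deduces \eqref{eq:main}. Throughout, $|\cdot|$ denotes the Euclidean norm of a vector or the size of a set, and $c,C$ are positive constants depending only on $d$.

\section{The polymer model of rigid bodies}\label{sec:bodies}

Let $\Gamma$ be $\Z^2$, $\Z\times\R$ or $\R^2$, with counting or Lebesgue measure on each factor, and put $\Omega=\Gamma\times\Z^{d-2}$. The sets $\Gamma\times\{y\}$ are called \emph{layers}; for $d=2$ there is only one. A \emph{body} is a finite non-empty list of points of $\Omega$, with repetitions allowed.

Given a family $\cP=(P_1,\dots,P_k)$ of bodies, translate $P_i$ by $x_i\in\Gamma$, with $x_1=0$. A \emph{link} is a pair of points from different bodies, so the links form a multigraph on $\{1,\dots,k\}$. For an oriented link $e$, let $h_e\in\Omega$ be the difference of its two translated points.

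A \emph{model} is a pair $(U,b)$ of bounded, measurable, even functions on $\Omega$, where $0\le U\le1$, and $b\ge0$ has bounded support. Its partition function is
\begin{equation}\label{eq:Z}
Z(\cP)=\sum_T\int_{\Gamma^{k-1}}\prod_{e\in T}b(h_e)\prod_{f\notin T}U(h_f)\,dx_2\cdots dx_k ,
\end{equation}
where $T$ runs over the spanning trees of the multigraph. For one body, $Z=1$. The weight of two independent polymers containing the bodies $i\neq j$ is
\[
Z_{i|j}(\cP)=\sum_{\substack{\cP=\cP'\sqcup\cP''\\ P_i\in\cP',\ P_j\in\cP''}}Z(\cP')\,Z(\cP'') .
\]
Fix an integer $\ell\ge2$. We say that a model \emph{has constant $\kappa$} if
\begin{equation}\label{eq:join}
Z(\cP)\ge\kappa\,Z_{i|j}(\cP)
\end{equation}
whenever $\cP$ has at most $\ell$ points in total and $P_i,P_j$ meet a common layer.

Consider a path of models $(U_\tau,b_\tau)$. Let $\nabla$ and $\dv$ act on a chosen set of continuous coordinates, possibly empty. We assume that the functions are smooth in $\tau$ and in these coordinates, and that their derivatives and the support of $b_\tau$ are bounded locally uniformly in $\tau$. We call the path an \emph{inflation} if, for a fixed $\mu>0$ and an odd vector field $v=v_\tau$,
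\begin{equation}\label{eq:infl}
\mu\nabla U=bv,\qquad \partial_\tau b\le-\dv(bv),\qquad -\mu\,\partial_\tau U\ge b|v|^2 .
\end{equation}
This section establishes two facts.
\begin{enumerate}[(i)]
\item If an inflation has constant $\kappa$ at some time, it has constant $\kappa$ at all earlier times.
\item Let $\Gamma=\R^2$, and let $u$ be smooth and non-decreasing, equal to $0$ near the origin and to $1$ near infinity. Then the \emph{radial model}
\begin{equation}\label{eq:radial}
U(z)=u(|z|),\qquad b(z)=\mu\,u'(|z|)/|z|
\end{equation}
has constant $2\pi\mu$.
\end{enumerate}

To prove (i), write $\partial_\tau b=-\dv(bv)-\eta$ with $\eta\ge0$, and differentiate \eqref{eq:Z}. For each $T$, use the displacements along its links as integration variables, and integrate each divergence by parts. The derivative in $h_e$, $e\in T$, falls on a factor $U(h_f)$ precisely when $e$ lies on the cycle $E$ that $f$ forms with $T$. Orient the links of $E$ around the cycle. Then $\sum_{g\in E}h_g$ does not depend on the positions of the bodies, so
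\[
\nabla_{h_e}U(h_f)=-\mu^{-1}b(h_f)\,v(h_f).
\]
Reversing $e$ does not change the operator $v(h_e)\cdot\nabla_{h_e}$, so the orientation may be chosen separately for each cycle.

Now collect the terms of $-\partial_\tau Z$ according to the cycle $E$, allowing cycles of two parallel links. The links of $E$ contribute the factor
\begin{align}
c_E&=\sum_{f\in E}(-\partial_\tau U)(h_f)\prod_{g\in E\setminus f}b(h_g)
+\frac1\mu\sum_{\substack{e,f\in E\\ e\ne f}}v(h_e)\cdot v(h_f)\prod_{g\in E}b(h_g)\nonumber\\
&\ge\frac1\mu\,\Big|\sum_{e\in E}v(h_e)\Big|^2\prod_{g\in E}b(h_g)\ \ge\ 0. \label{eq:square}
\end{align}
The terms containing $\eta$ have the same form, with $E=\{e\}$ a single link and $c_E=\eta(h_e)$. In both cases the remaining links of $T$ form an arbitrary spanning tree of the multigraph with $E$ contracted.

Let $J$ be the set of bodies met by $E$, and fix their relative positions $\xi$. Write $\cP/\xi$ for the family in which these bodies are merged into one. Including the factors $U$ internal to $J$ in the coefficient, we find
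\begin{equation}\label{eq:dZ}
-\partial_\tau Z(\cP)=\sum_{|J|\ge2}\int c_J(\xi)\,Z(\cP/\xi)\,d\xi .
\end{equation}
Here $c_J\ge0$, and $c_J$ does not depend on the bodies outside $J$.

By the product rule, $Z_{i|j}$ satisfies the same equation, except that the sets $J$ containing both $i$ and $j$ are absent. Thus $D=Z-\kappa Z_{i|j}$ obeys
\[
-\partial_\tau D(\cP)\ \ge\sum_{J\not\supset\{i,j\}}\int c_J(\xi)\,D(\cP/\xi)\,d\xi ,
\]
where a merged body inherits the index $i$ or $j$ if it contains that body. The family $\cP/\xi$ has fewer bodies and the same number of points, and its two marked bodies still meet a common layer. For two bodies the sum is empty. By induction on the number of bodies, $D(\cP)$ is non-increasing up to the final time, and hence non-negative. This proves (i). The same induction applies if every $D(\cP)$ has a non-negative limit as $\tau\to\infty$.

For (ii), write $z=(x,y)\in\R^2\times\Z^{d-2}$, and note that $\mu\nabla_xU=x\,b$. The path
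\[
U_\tau(x,y)=U(e^{-\tau}x,y),\qquad b_\tau(x,y)=e^{-2\tau}b(e^{-\tau}x,y)
\]
satisfies \eqref{eq:infl} with equalities, for $v=x$. After rescaling the integration variables, its effect is to shrink the planar coordinates of every body by $e^{-\tau}$. By dominated convergence it is therefore enough to prove $Z=2\pi\mu Z_{i|j}$ for bodies whose planar coordinates all vanish.

This identity is a form of dimensional reduction \cite{bi}, and can be checked directly. For such bodies, $x=x_j-x_i$ is the sum of the planar parts of the $h_e$ along the path of $T$ from $i$ to $j$. Insert $1=x\cdot x/|x|^2$ in \eqref{eq:Z}, and expand one factor $x$ along this path. In the term for $e$, the factor $b(h_e)$ is replaced by $\mu\nabla U(h_e)\cdot x/|x|^2$.

Deleting $e$ leaves spanning trees of two families $\cP'\ni P_i$ and $\cP''\ni P_j$. Fix these trees and the relative positions within each family. Let $\Phi(x)$ be the product of $U$ over all links between the two families. Summing over $e$ and integrating over $x$ gives
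\[
\mu\int_{\R^2}\frac{x}{|x|^2}\cdot\nabla\Phi(x)\,dx=2\pi\mu .
\]
Indeed, $\Phi=1$ for large $x$, and $\Phi=0$ near $x=0$ because $P_i,P_j$ meet a common layer. The remaining factors sum to $Z_{i|j}$, which proves (ii).

We record two further rules. Say that $(U,b)$ \emph{dominates} $(U',b')$ if $U\ge U'$ and $b\ge b'$. Linear interpolation from the first model to the second is an inflation with no chosen coordinates. So \emph{a model inherits the constant of any model that it dominates}.

Secondly, suppose that
\begin{equation}\label{eq:trunc}
(1-\ell^{-2})\,U'\le U\le U' .
\end{equation}
There are at most $\ell^2/2$ links, so replacing $U'$ by $U$ decreases $Z$ by a factor of at most $2$, and does not increase $Z_{i|j}$. If $(U',b)$ has constant $\kappa$, then $(U,b)$ has constant $\kappa/2$.

\section{The shell model on the lattice}\label{sec:shell}

Take $\Gamma=\Z^2$, an integer $K\ge180$ and $\delta>0$, and put $L=1.1K$. The \emph{shell model} is
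\begin{equation}\label{eq:shell}
U(z)=\ind\{|z|>K\},\qquad b(z)=\delta\,\ind\{K<|z|\le L\}.
\end{equation}
We shall show that \emph{if $\log\ell\le K^{d+1}$, the shell model has constant}
\begin{equation}\label{eq:kappa}
\kappa=c\,\delta\,e^{-400K^d}.
\end{equation}
The two planar coordinates will be made continuous one at a time. Each step needs bonds slightly beyond the range of the repulsion. The width of the shell supplies them, by leaving room for a repulsive tail whose far end can be neglected.

Put $A=40K^d$ and $\varphi_r(z)=\min(1,e^{-A(|z|-r)})$. On any of the three spaces, let $M(r,\beta)$ be the model
\[
U=1-\varphi_r,\qquad b=\beta\,\varphi_r\,\ind\{r<|z|\le L\}.
\]
Its \emph{truncation} has the same $b$, and $U'=1-\varphi_r\ind\{|z|\le L-1\}$. For $r\le K+8$ we have $A(L-1-r)\ge2K^{d+1}\ge2\log\ell$, so \eqref{eq:trunc} holds. Note also that $e^A\ge L+1$.

The basic step is the following. \emph{Let $r\in\{K,K+4\}$, and replace one factor $\Z$ of $\Gamma$ by $\R$. If $M(r+4,\beta e^{-4A}/4)$ has constant $\kappa$ on the new space, then $M(r,\beta)$ has constant $\kappa/2$ on the old one.}

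To see this, write $z=(\bar z,t)$, where $t$ is the coordinate in question. Let $\omega$ be a smooth even probability density supported in $|t|<1/(2\ell)$, with distribution function $H$. Extend the truncation of $M(r,\beta)$ to the new space by
\[
\tilde U(\bar z,t)=U'(\bar z,[t]),\qquad \tilde b(\bar z,t)=\sum_{j\in\Z}b(\bar z,j)\,\omega(t-j),
\]
where $[t]$ is the nearest integer, with ties rounded towards zero. For bodies in the old space, the rounding errors along any path of a spanning tree total less than $1/2$. The extension therefore has the same partition functions as the truncation, and it suffices to show that it has constant $\kappa$.

For fixed $\bar z$ and integers $j\ge0$, put $z_j=(\bar z,j)$ and
\[
g_j=\varphi_{r+1}(z_j)\,\ind\{r<|z_j|\le L\},\qquad F_j=\min\Big(1,\sum_{i\ge j}g_i\Big),\qquad m_j=F_j-F_{j+1}.
\]
Then $0\le m_j\le g_j$ and $\sum_jm_j\le1$. Since $\sum_{i\ge j}g_i\le e^A\varphi_{r+1}(z_j)$, we have
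\begin{equation}\label{eq:Fup}
F_j\le\varphi_{r+2}(z_j),\qquad\text{and}\qquad m_j=g_j\ \text{ if }|z_j|\ge r+2 .
\end{equation}
We also have
\begin{equation}\label{eq:Flow}
F_{j+1}\ge\varphi_r(z_j)\quad\text{if }|z_j|\le L-1 .
\end{equation}
Indeed, if $|z_{j+1}|>r$ then $g_{j+1}\ge\varphi_r(z_j)$. Otherwise the first $i$ with $|z_i|>r$ exceeds $j$ and has $g_i=1$.

We now start walls at $t=\pm j$, and move them outwards at speeds $s\in[0,1]$. With $\mu=\beta e^{-A}/4$ and $0\le\tau\le1$, define
\begin{align*}
1-U_\tau(z)&=\sum_{j\ge0}m_j\int_0^12s\,\big[H(t+j+s\tau)-H(t-j-s\tau)\big]\,ds ,\\
b_\tau(z)&=2\mu\sum_{j\ge0}m_j\int_0^1\big[\omega(t+j+s\tau)+\omega(t-j-s\tau)\big]\,ds .
\end{align*}
Give the two terms in $b_\tau$ the velocities $-s$ and $s$ respectively. Direct differentiation shows that inserting the velocity in the integrand of $b_\tau$ gives $\mu\,\partial_tU_\tau$, and inserting its square gives $-\mu\,\partial_\tau U_\tau$. Moreover $\partial_\tau b_\tau=-\mu\,\partial_t^2U_\tau$. Take $v$ to be the mean velocity, and $v=0$ where $b_\tau=0$. By the Cauchy--Schwarz inequality, \eqref{eq:infl} holds in the coordinate $t$.

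At $\tau=0$ we have $1-U_0(z)\ge F_{j+1}$ for $j=|[t]|$, so $U_0\le\tilde U$ by \eqref{eq:Flow}. Since $4\mu m_j\le\beta e^{-A}g_j\le b(z_j)$, we also have $b_0\le\tilde b$. Thus the extension dominates $(U_0,b_0)$.

At $\tau=1$, only the indices $j>|t|-2$ contribute to $1-U_1$. By \eqref{eq:Fup}, $1-U_1\le\varphi_{r+4}$. If $r+4<|z|\le L$, the term $j=\lfloor|t|\rfloor$ of $b_1$ contains at least half the mass of $\omega$, so
\[
b_1(z)\ge\mu m_j=\mu\,\varphi_{r+1}(z_j)\ge\mu e^{-3A}\varphi_{r+4}(z).
\]
Hence $(U_1,b_1)$ dominates $M(r+4,\beta e^{-4A}/4)$. The results of Section~\ref{sec:bodies} now give the basic step.

The shell model dominates $M(K,\delta)$. Two applications of the basic step lead to $M(K+8,\beta)$ with $\Gamma=\R^2$ and $\beta=\delta e^{-8A}/16$. It remains to compare this with a radial model.

Let $1-u$ be the convolution of the function
\[
s\longmapsto\min\big(1,e^{-A(s-K-9)}\big)\,\ind\{s\le L-\tfrac12\}
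\]
with a fixed smooth probability density supported in $(-\frac12,\frac12)$. Then $u$ is non-decreasing, equals $0$ for $s\le K+8$, and equals $1$ for $s\ge L$. Furthermore
\[
1-u(|z|)\ge\varphi_{K+8}(z)\ \text{ for }|z|\le L-1,\qquad u'(|z|)\le Ce^{2A}\varphi_{K+8}(z).
\]
So the truncation of $M(K+8,\beta)$ dominates the radial model \eqref{eq:radial} with $\mu=\beta e^{-2A}/C$. Allowing a factor $2$ for each of the three truncations, we obtain the constant $c\,\delta e^{-10A}$, which is \eqref{eq:kappa}.

\section{Lattice animals as shell polymers}\label{sec:animals}

We now fix one of the three classes of animals, and take $K$ sufficiently large. We wish to realise each bond of the shell model by a lattice path. The vertices of these paths must not take part in the repulsion, so we first select the sites that do.

We consider finite subgraphs of $\Z^d$, not necessarily connected. They are required to be forests in the case of trees, and induced subgraphs in the case of polyominoes. The \emph{halo} of such a graph is the set of sites within $\ell^\infty$-distance $1$ of a vertex. A \emph{labelled graph} $X$ carries a label $0$, $1$ or $2$ at each site of its halo. Its weight is
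\[
q(X)=\lambda^{-\#\text{vertices}}\;3^{-\#\text{halo sites}} .
\]
Summing over the labellings of an animal with $n$ vertices gives $\lambda^{-n}$.

Put $\rho=4\sqrt d$. A \emph{chord} of $X$ is a segment $[u,v]$ such that $u$ and $v$ have label $2$, $K<|u-v|\le L$, and the midpoint site $\lfloor(u+v)/2\rfloor$, rounded in each coordinate, lies in the halo. A halo site is \emph{covered} by any chord within distance $\rho$ of it. It is an \emph{anchor} unless it is covered and has label $0$.

Let $R(X)$ be the set of anchors. Every halo site is within $L+\rho$ of an anchor. So if $X$ has $n$ vertices,
\begin{equation}\label{eq:sizes}
|R(X)|\le3^dn,\qquad n\le CK^d\,|R(X)| .
\end{equation}
For a finite non-empty $R\subset\Z^d$, let $\alpha(R)$ be the sum of $q(X)$ over connected $X$ with $R(X)=R$.

The result of this section is an exact representation of $\alpha$. \emph{For $\delta=e^{-CK^d}$, with $C$ large enough, there is a translation-invariant function $w\ge0$ on finite sets such that}
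\begin{equation}\label{eq:rep}
\alpha(R)=\sum_{\{P_1,\dots,P_k\}}\ \prod_{i=1}^kw(P_i)\ \sum_T\prod_{e\in T}b(h_e)\prod_{f\notin T}U(h_f).
\end{equation}
Here the first sum is over the partitions of $R$, the blocks are regarded as bodies in their actual positions, and $(U,b)$ is the shell model. We shall define a gluing operation, obtain $w$ by inverting it, and then prove that $w$ is non-negative.

Call $X$ \emph{separated} if the anchor sets of its components, each computed from that component alone, are at mutual distance greater than $K$. We need a version of this condition in terms of the whole graph. A site \emph{belongs} to a component if it lies in the halo of that component. Two halo sites are \emph{tied} if they coincide, or if they are anchors of $X$ at distance at most $K$, or if one is an end of a chord of $X$ covering the other.

We claim that \emph{$X$ is separated if and only if tied sites never belong to different components. In that case, the chords and anchors of $X$ are those of its components.}

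Suppose first that tied sites never belong to different components. Then the halos are disjoint. The ends of a chord, its midpoint site and all the sites it covers lie in a single halo. So chords and anchors can be computed in each component alone, and $X$ is separated.

Conversely, let $X$ be separated. Define the \emph{skeleton} of a component to be the union of its own anchors and chords. Its halo is within $\rho$ of its skeleton. For $p=(1-s)u_0+su_1$ and $p'=(1-s')u_0'+s'u_1'$, the quantity
\[
|p-p'|^2+s(1-s)|u_0-u_1|^2+s'(1-s')|u_0'-u_1'|^2
\]
is a convex combination of the four numbers $|u_i-u_j'|^2$. Hence different skeletons are more than $(K^2-L^2/2)^{1/2}>0.6K$ apart. Taking $p$ to be an anchor, and using $(K^2-L^2/4)^{1/2}>0.8K$, gives
\begin{equation}\label{eq:far}
\operatorname{dist}(\text{anchor of one component},\ \text{halo of another})>0.8K-\rho .
\end{equation}
The ends of a chord of $X$ have label $2$, so they are anchors of their components. They are within $0.55K+\rho$ of the midpoint site. By \eqref{eq:far}, all three sites belong to one component. The chord is therefore part of the skeleton of that component, and covers no site of any other. This proves the claim.

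We turn to the gluing. A \emph{bond} is a pair $e=\{u,v\}$ of anchors with $K<|u-v|\le L$, where $u$ denotes the lexicographically first end. Let $Y$ be separated, and let $u,v$ belong to different components $S,S'$. All choices below are made by fixed local rules that commute with translations.

Take lattice paths from the midpoint site to $u$ and to $v$, each within $2\sqrt d$ of its half of $[u,v]$. By \eqref{eq:far}, the first path is more than $0.2K$ from every component except $S$, and the second is more than $0.2K$ from every component except $S'$.

Follow the first path up to the first site $p$ for which the cube $Q=p+\{-1,0,1\}^d$ contains a site adjacent to a vertex of $S$. This site exists because $u$ is in the halo of $S$. The cube contains no vertex, since each of its sites is adjacent to a site of the preceding cube. Add to the graph the sites followed so far, and a path within $Q$ from $p$ to a site $s$ adjacent to a vertex $t$ of $S$. Do the same along the second path, obtaining $s'$ and $t'$. For trees and bond animals, the new edges are those of a spanning tree of the added sites, together with $st$ and $s't'$.

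For polyominoes all adjacent vertices are joined, so $s$ must be chosen with more care. Let $e_1,e_2$ be the unit vectors. If one of the sites $p\pm e_i$ is adjacent to $S$, take it as $s$. It has exactly one neighbour in $S$. Otherwise $s$ is a corner of $Q$, say $p+e_1+e_2$, which we reach through $p+e_1$. Its possible neighbours in $S$ are $t_1=s+e_1$ and $t_2=s+e_2$.

If only one of these is present, or if both are present and are joined through $s+e_1+e_2$, nothing more is done. In the remaining case, the only possible neighbour of $t_1$ in $S$ is $t_1+e_1$. Then $t_1$ is a leaf, and we delete it. Its halo is contained in the halos of $s$ and $t_1+e_1$, so no halo site is lost.

Finally we adjust the labels. New halo sites receive $0$, and $u,v$ receive $2$. Then $[u,v]$ is a chord, which covers all the new halo sites. Any former anchor that has label $0$ and is now covered receives the label $1$. Denote the result by $g_e(Y)$. The construction has three properties.
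\begin{enumerate}[(a)]
\item The halo, the set of sites labelled $2$ and the set of chords can only grow. The merged component has exactly the anchors of $S$ and $S'$. Hence $g_e(Y)$ is separated, with the same anchors as $Y$.
\item All changes occur within $3K$ of $u$, and are determined by $Y$ within $5K$ of $u$. Indeed, a new chord has an end at $u$ or $v$, or has a new midpoint site. By the claim, chords and anchors can be found without knowing the components.
\item Whatever the graph is outside this larger ball, the change affects the components as a single new edge $tt'$ would.
\end{enumerate}

For a function $F$ on separated labelled graphs, define
\[
(GF)(X)=\sum_{(Y,e):\ g_e(Y)=X}F(Y),\qquad \tilde w=e^{-\delta G}q .
\]
For each $X$ the exponential series is a finite sum. A sequence of gluings producing $X$ is an interleaving of sequences producing its components. Every such interleaving is allowed, since the anchors never change. As $q$ is a product over components, so is $\tilde w$.

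Let $w(P)$ be the sum of $\tilde w(X)$ over connected $X$ with $R(X)=P$. We sum the identity $q=e^{\delta G}\tilde w$ over connected $X$ with anchor set $R$. A sequence of gluings makes a graph with $k$ components connected exactly when its bonds form a spanning tree on those components. The $(k-1)!$ orderings of this tree cancel the factorial in the exponential. This gives \eqref{eq:rep}, and it remains to prove that $\tilde w\ge0$.

Call two bonds \emph{distant} if their first ends are more than $10K$ apart, and \emph{near} otherwise. By (b), successive gluings at distant bonds commute. We also need the converse. \emph{If $e,f$ are distant and $g_e(Y_1)=X=g_f(Y_2)$, then there is a unique separated $Y$ with $g_f(Y)=Y_1$ and $g_e(Y)=Y_2$.}

The only candidate for $Y$ is obtained from $X$ by undoing both local changes. The status of a site as an anchor cannot depend on both changes, so $R(Y)=R(X)$. Chords of $Y$ are chords of $Y_1$ and of $Y_2$. Thus sites tied in $Y$ are tied in both $Y_1$ and $Y_2$.

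A site belonging to a component of $Y$ also belongs to the corresponding component of each $Y_i$. This needs checking only when a leaf $t_1$ is deleted. Its halo then passes to $s$ and $t_1+e_1$. These lie in one component of $Y_i$, because their halos meet and $Y_i$ is separated.

Suppose now that two tied sites belong to different components of $Y$. By the claim, these two components must be merged in $Y_1$ and also in $Y_2$. By (c), the two changes then join the same pair of components, so $X$ has as many components as $Y_1$. This contradicts $X=g_e(Y_1)$. Hence $Y$ is separated. The ends of $e$ belong to different components of $Y_1$, and therefore of $Y$, and likewise for $f$. Both gluings are thus defined on $Y$, and by (b) they give the stated results.

Now fix $X$, and write
\begin{equation}\label{eq:gas}
\frac{\tilde w(X)}{q(X)}=\sum_I(-\delta)^{|I|}\zeta(I),\qquad
\zeta(I)=\frac1{|I|!}\sum_{\text{orderings of }I}\ \sum_Y\frac{q(Y)}{q(X)} .
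\end{equation}
Here $I$ runs over sets of bonds of $X$, and $Y$ over the graphs that give $X$ when glued along $I$ in the given order. By (b), $0\le\zeta(I)\le B^{|I|}$ for some $B=e^{CK^d}$.

Suppose that $I=I_1\sqcup I_2$, with every bond of $I_1$ distant from every bond of $I_2$. Fix an ordering of $I$. Repeated use of commutation and its converse gives a bijection between the graphs $Y$ for $I$ and the pairs $(Y_1,Y_2)$ for the induced orderings of $I_1$ and $I_2$. The two sets of changes occupy disjoint regions, so $q(Y)q(X)=q(Y_1)q(Y_2)$. A uniform ordering of $I$ induces independent uniform orderings of its parts. Therefore
\[
\zeta(I)=\zeta(I_1)\,\zeta(I_2).
\]

It follows that \eqref{eq:gas} is the partition function of a hard-core gas of clusters. A cluster is a set $\gamma$ of bonds that is connected under nearness, and its activity is $(-\delta)^{|\gamma|}\zeta(\gamma)$. Two clusters are incompatible if a bond of one is near a bond of the other. By the theorem of Koteck\'y and Preiss \cite{kp}, such a partition function is non-zero provided that, for every $\gamma$,
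\[
\sum_{\gamma'\text{ incompatible with }\gamma}\delta^{|\gamma'|}\zeta(\gamma')\,e^{|\gamma'|}\le|\gamma| .
\]
Each bond is near at most $\Delta=CK^{2d}$ bonds, and so lies in at most $(e\Delta)^m$ clusters of size $m$. The condition therefore holds whenever $0\le\delta\le(2e^2\Delta^2B)^{-1}$. On this interval \eqref{eq:gas} is real, continuous and non-zero, and it equals $1$ at $\delta=0$. It is thus positive, which completes the proof of \eqref{eq:rep}.

\section{The counting exponent}\label{sec:count}

We can now combine the representation with the joining inequality. For large $N$, take
\[
\ell=N^4,\qquad K=\big\lceil(4\log N)^{1/(d+1)}\big\rceil ,
\]
and choose $\delta$ as in Section~\ref{sec:animals}. By \eqref{eq:kappa}, the shell model has a constant $\kappa=e^{-CK^d}$. In what follows, sets are summed up to translation.

Put $\alpha_m=\sum_{|R|=m}\alpha(R)$, and let $n_y(R)$ be the number of points of $R$ in layer $y$. We first show that, for $m\le\ell$,
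\begin{equation}\label{eq:quad}
m\,\alpha_m\ \ge\ \kappa\sum_{|R'|+|R''|=m}\alpha(R')\,\alpha(R'')\sum_{y',y''}\frac{n_{y'}(R')\,n_{y''}(R'')}{n_{y'}(R')+n_{y''}(R'')} ,
\end{equation}
where the last sum is over occupied layers.

In each term of \eqref{eq:rep}, mark an ordered pair of points $p',p''$ that lie in different blocks and in a common layer $y$. Give this pair the weight $1/n_y(R)$. The total weight of all pairs is at most $|R|$, so the marked sum over $|R|=m$ is at most $m\alpha_m$.

Number the $k$ blocks, at the price of a factor $1/k!$. The marking weight does not change when the blocks are translated within their layers. Summing over these translations gives $Z(\cP)$. By \eqref{eq:join}, this is at least $\kappa Z_{i|j}(\cP)$, where $i,j$ are the marked blocks. The substitution is legitimate because $w\ge0$.

The bodies are now divided into two independent families, of sizes $k'$ and $k''$. Counting the divisions changes $1/k!$ into $1/(k'!\,k''!)$, so each family sums to a factor $\alpha$ by \eqref{eq:rep}. Given $p'\in R'$ and $p''\in R''$, the condition that they share a layer fixes the relative position of $R'$ and $R''$ in the last $d-2$ coordinates. Summing over $p',p''$ gives \eqref{eq:quad}.

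The shell model is symmetric in the coordinates. Hence \eqref{eq:quad} holds, with the same $\alpha$, for layers parallel to any coordinate plane. Call a layer \emph{light} for $R$ if $n_y(R)\le2|R|^{2/d}$. Call $R$ \emph{good} for a coordinate plane if at least $|R|/d^2$ of its points lie in light layers parallel to that plane.

Every $R$ is good for some plane. This is clear for $d=2$. For $d\ge3$, let $R_0$ consist of the points of $R$ that lie in no light layer of any direction. Each projection of $R_0$ onto $d-2$ coordinates has at most $\frac12|R|^{1-2/d}$ points. The Loomis--Whitney inequality \cite{lw} implies that a finite set $E\subset\Z^d$ has a projection onto $d-1$ coordinates with at least $|E|^{1-1/d}$ points. Applying it twice gives $|R_0|^{1-2/d}\le\frac12|R|^{1-2/d}$. So $|R_0|\le|R|/2$, and one of the $\binom d2$ planes has the required property.

Put $W_M=\sum_{M\le m<2M}\alpha_m$. Choose a plane whose good sets contribute at least $W_M/d^2$ to this sum. For two such sets, the last sum in \eqref{eq:quad} is at least $cM^{2-2/d}$, as one sees by keeping only the light layers. Summing \eqref{eq:quad} over $2M\le m<4M$ gives
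\[
W_{2M}\ge c_0\,\kappa\,M^{1-2/d}\,W_M^2\qquad(4M\le\ell),
\]
with $c_0=c_0(d)>0$. The numbers $V_M=c_0\kappa M^{1-2/d}W_M$ therefore satisfy
\begin{equation}\label{eq:double}
V_{2M}\ge V_M^2\qquad(4M\le\ell).
\end{equation}

On the other hand, \eqref{eq:sizes} and $a_n\le\lambda^n$ give $W_M\le CK^dM$, and so $V_M\le CK^dM^2$. Suppose that $V_M\ge2$ for some $M\le3^dN$. Applying \eqref{eq:double} $\lfloor\log_2N\rfloor$ times gives $V_{M'}\ge2^{N/2}$ for some $M'\le3^dN^2$. This is impossible for large $N$. Hence $V_M<2$ for all $M\le3^dN$.

Using \eqref{eq:sizes} once more, and summing over $M=1,2,4,\dots$, we conclude that
\[
\sum_{n\le N}n^{1-2/d}a_n\lambda^{-n}\ \le\ CK^d\sum_{m\le3^dN}m^{1-2/d}\alpha_m\ \le\ \frac{CK^d\log N}{\kappa}\ \le\ e^{CK^d}.
\]
This is \eqref{eq:main} for large $N$. Increasing $C$ covers the remaining values.

\section{Summary}

We have bounded the number of lattice animals by comparison with a continuum polymer for which dimensional reduction is exact. In the averaged form \eqref{eq:main}, the bound reaches the Parisi--Sourlas exponent for polyominoes, trees and bond animals in the plane. In higher dimensions it gives the exponent $2-2/d$ for trees and bond animals, and so shows that their critical generating functions are finite.

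The comparison works in one direction only, because of the square in \eqref{eq:square}. A proof of $\theta\le1$ along these lines would have to control the weight lost to merged bodies during the inflation. In three dimensions we have treated the third coordinate by a projection inequality, which gives $4/3$ against the predicted $3/2$. It also remains open whether the planar bound $a_n\le n^{-1+o(1)}\lambda^n$ holds for every $n$.

\end{document}
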